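\documentclass{amsart}
\usepackage{amssymb,amscd}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\PE}{\mathcal P}
\newcommand{\Gr}{\mathrm{Gr}_2}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\RP}{\R\mathrm P}

\title{Long knots in the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\K_{n,j}$ be the space of long embeddings of $\R^j$ in $\R^n$, with $n-j\ge3$. Restricting a knot to the round circles of $S^j$ defines a map from $\K_{n,j}$ to the infinite loop space of an explicit Thom spectrum over the Grassmannian of $2$--planes in $\R^{j+1}$. This map is shown to be $(3n-4j-5)$--connected, and $(3n-4j-4)$--connected if $j>1$ and $n-j$ is even. Neither bound can be improved. The metastable homotopy groups of $\K_{n,j}$ are therefore normal bordism groups of a Grassmannian, and graphing becomes the inclusion of one Grassmannian in the next. As applications, $\pi_2\K_{5,2}\cong\Z_{12}$ and $\pi_6\K_{7,2}\cong\Z_2\oplus\Z_2$, and for $n\ge3j$ the inclusion $\K_{n,j}\to\K_{n+i,j}$ is null-homotopic exactly when $i\ge j$.
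\end{abstract}

\maketitle

\section{Introduction}

The first knotted spheres of co-dimension $q=n-j\ge3$ lie on the line $2n=3j+3$, where Haefliger \cite{Ha} classified them. Budney \cite[Proposition 3.9]{Bu} extended this to families. He showed that the space $\K_{n,j}$ of long knots is $(2n-3j-4)$--connected, that its next homotopy group is $\Z$ or $\Z_2$, and that graphing $\Omega\K_{n-1,j-1}\to\K_{n,j}$ is onto on homotopy groups through dimension $2q-5$. This paper replaces that one group by the integral homotopy type of $\K_{n,j}$ in the whole metastable range.

Let $\gamma$ be the tautological bundle over $\Gr(\R^{j+1})$, and let $\gamma_k$ be the associated plane bundle on which rotations act $k$ times as fast. Form the Thom spectrum
\[
G_{n,j}=\Sigma^{-j-1}\,\Gr(\R^{j+1})^{\xi_q},\qquad \xi_q=q\gamma+\gamma_0-\gamma_3-\gamma_4 .
\]
Its bottom cell has dimension $2n-3j-3$. The main result, Theorems \ref{main} and \ref{sharp}, is that for $q\ge3$ an explicit map
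\[
\nu\colon\K_{n,j}\longrightarrow\Omega^\infty G_{n,j}
\]
is $\kappa$--connected, where
\[
\kappa=\begin{cases}3n-4j-5& j=1\text{ or }q\text{ odd},\\ 3n-4j-4& j>1\text{ and }q\text{ even},\end{cases}
\]
and that it is never $(\kappa+1)$--connected when $\kappa\ge0$. In terms of normal bordism,
\[
\pi_i\K_{n,j}\cong\Omega_{\,i-(2n-3j-3)}\bigl(\Gr(\R^{j+1});\xi_q\bigr)\qquad\text{for }0\le i<\kappa .
\]
Budney's computation is the case of $0$--dimensional bordism. The failure of graphing to be an equivalence is described up to dimension about $3q$, for every $j$.

Several parts of this picture were known. The rational homotopy groups of $\K_{n,j}$ are given by the graph complexes of Fresse, Turchin and Willwacher \cite{FTW}. Mu\~noz-Ech\'aniz \cite{ME} describes the homotopy groups through dimension $2n-j-6$ after inverting $2$, in terms of Haefliger's knot groups and dihedral homotopy orbits of spheres. The description here includes the prime $2$ and does not take Haefliger's groups as input. Its range is longer than his if $n>3j$, while for small co-dimension his is longer at odd primes. For $j=1$ the groups in our range can be read off from the third stage of the embedding tower \cite{BCSS}, and there are $p$--local results beyond it \cite{BH}. For $i\le 2q-6$ graphing identifies $\pi_i\K_{n,j}$ with a group of isotopy classes, and those groups were studied in the metastable range by Milgram \cite{Mi}. Koytcheff \cite{Ko} extended Budney's computation to links.

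The use of circles is inspired by the quadrisecant formula of \cite{BCSS}, and by the counts of five cocircular points due to Flowers \cite{Fl} and Budney \cite{Bu2}. Orthogonal calculus was applied to the stable homotopy type of embedding spaces by Arone \cite{Ar}. The scanning argument in Section \ref{scan} follows Goodwillie, Krannich and Kupers \cite{GKK}.

\begin{defn}\quad
\begin{itemize}
\item Throughout, $j\ge1$, $q=n-j$ and $\R^n=\R^j\oplus\R\oplus U$, so $\dim U=q-1$.
\item $\K_{n,j}$ is the space of smooth embeddings $\R^j\to\R^n$ which agree with the inclusion outside $D^j$ and carry $D^j$ into the box $D^j\times[-1,1]\times U$. By rescaling, the shape of the box does not affect the weak homotopy type.
\item $\CE(A,M)$ is the space of concordance embeddings $A\times I\to M\times I$, and $\PE_{n,j}=\CE(D^{j-1},D^{n-1})$. One has $\PE_{n,1}\simeq\K_{n,1}$, and for $j\ge2$ a fibre sequence
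\begin{equation}\label{pe}
\K_{n,j}\to\PE_{n,j}\to\K_{n-1,j-1}.
\end{equation}
Its connecting map is graphing, $\gr(f)(x_1,y)=(x_1,f(x_1)(y))$ \cite[Proposition 3.2]{Bu}.
\item $\gamma_k$ is the representation of $O(2)$ on $\mathbb C$ in which rotation by $\theta$ acts as $e^{ik\theta}$ and the standard reflection acts as conjugation. The same symbol denotes the associated bundles. Thus $\gamma_1=\gamma$ and $\gamma_k\otimes\gamma=\gamma_{k+1}\oplus\gamma_{k-1}$. Put $\Gamma=\gamma_1\oplus\gamma_2\oplus\gamma_3\oplus\gamma_4$.
\item A map is $k$--connected if all its homotopy fibres are $(k-1)$--connected. $Q$ denotes $\Omega^\infty\Sigma^\infty$.
\item For $a_i\ge2$, $F(a_1,\dots,a_k)$ is the total homotopy fibre of the cube obtained from $S^{a_1}\vee\dots\vee S^{a_k}$ by collapsing summands. By the Hilton--Milnor theorem its first homotopy group is in dimension $1+\sum(a_i-1)$. By the Blakers--Massey and Freudenthal theorems, the natural maps
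\begin{equation}\label{bm}
F(a,b)\to\Omega S^{a+b}\to\Omega QS^{a+b}
\end{equation}
are $(2a+b-2)$--connected for $a\le b$.
\end{itemize}
\end{defn}

Section \ref{degree} assigns to a knotted circle a map out of the unit ball of $\Gamma$, equivariantly for $O(2)$. The symmetry of the trefoil forces the resulting degree to be $\pm1$. Section \ref{circles} applies this to all round circles in $S^j$ at once, which produces $\nu$ and accounts for $\xi_q$.

Section \ref{scan} proves that $\nu$ is highly connected. Graphing and scanning together cut $\K_{n,j}$ into pieces which are spheres in the metastable range, one for each Schubert cell. These are matched with the cells when $q$ is large, and orthogonal calculus carries the result down to $q=3$. Section \ref{end} finds the exact connectivity, and Section \ref{comp} contains computations and open questions.

\section{An equivariant degree for knotted circles}\label{degree}

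Let $P$ be a Euclidean plane with unit circle $S$, and let $Z$ be an inner product space. In this section a \emph{knot} is a smooth map $g\colon S\to Z\setminus0$ such that $g/|g|$ is an embedding. An embedding $h\colon S\to V$ gives the knot $(1,h)$ in $\R\oplus V$. For a probability measure $\rho$ on $S$ and an orientation-preserving homeomorphism $\phi$ of $S$, put
\[
t(g,\rho,\phi)=\int_S g(z)\otimes\phi(z)\,d\rho\ \in Z\otimes P .
\]
Its contraction with $v\in P$ is $t_v=\int\langle\phi,v\rangle g\,d\rho\in Z$. For $v\ne0$ the function $\langle\phi,v\rangle$ has exactly two zeros, and changes sign at both.

\begin{lem}\label{pos}
Suppose $\rho$ has full support.
\begin{enumerate}
\item If $g=(1,h)$ and some linear projection of $h$ is a strictly convex plane curve, then $t_v\neq0$ for all $v\ne0$.
\item If $\int\phi\,d\rho=0$, then the matrix $\mu=\int z\otimes\phi(z)\,d\rho$ has positive determinant.
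\end{enumerate}
\end{lem}

\begin{proof}
(1) Join the points of the convex curve at which $\langle\phi,v\rangle$ vanishes by a line. An affine equation of this line gives a linear combination of the components of $g$ having the same sign as $\langle\phi,v\rangle$ everywhere. The corresponding combination of the components of $t_v$ is positive.

(2) Part (1) with $h(z)=z$ shows that $\mu$ is invertible. The pairs $(\rho,\phi)$ in question form a connected set, since $\phi$ is arbitrary and $\phi_*\rho$ ranges over a convex set. For the uniform measure and $\phi=\mathrm{id}$ one has $\mu=\frac12I$.
\end{proof}

Let $B_k$ be the space of probability measures on $S$ supported on at most $k$ points.

\begin{lem}\label{atoms}
$t(g,\rho,\phi)\ne0$ if $\rho\in B_3$. The same holds if $\rho$ has four atoms and $\phi$ carries them to the vertices of a square.
\end{lem}

\begin{proof}
Suppose $\sum m_k\,g(x_k)\otimes u_k=0$, where the $m_k$ are positive, the $x_k$ are distinct, and the $u_k$ are distinct unit vectors. One term is impossible. With two terms $u_2=-u_1$, so $g(x_1)$ and $g(x_2)$ lie on the same ray. With three terms the $u_k$ span $P$, so the $g(x_k)$ span a line, and a line contains only two rays. For a square $u_1,\dots,u_4$, contracting with $u_1$ gives $m_1g(x_1)=m_3g(x_3)$. Each case contradicts the definition of a knot.
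\end{proof}

Suppose $\rho$ has four atoms, at angles $x_1<x_2<x_3<x_4<x_1+2\pi$ with mean $\bar x$. For $s\in[0,1]$ let $\phi_{\rho,s}$ be the homeomorphism which is linear in the angle between atoms and sends
\[
x_k\longmapsto(1-s)x_k+s\bigl(\bar x+(k-\tfrac52)\tfrac\pi2\bigr).
\]
This does not depend on the choice of first atom or of orientation. It is the identity for $s=0$, and takes the atoms to a square for $s=1$. For $\rho\in B_3$ put $\phi_{\rho,s}=\mathrm{id}$.

Let $\mathcal X$ be the space of knots in Hilbert space, with the $C^1$ metric. Let $\mathcal B\subset\mathcal X\times(B_4\setminus B_3)$ be the set of $(g,\rho)$ such that $t(g,\rho,\phi_{\rho,s})=0$ for some $s$.

\begin{lem}\label{closed}
The closure of $\mathcal B$ in $\mathcal X\times B_4$ misses $\mathcal X\times B_3$.
\end{lem}

\begin{proof}
Suppose a sequence in $\mathcal B$ converges to $(g_\infty,\rho_\infty)\in\mathcal X\times B_3$. We may assume that the atoms $x_k$, their masses $m_k$ and the numbers $s$ converge. Write $\phi=\phi_{\rho,s}$.

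Suppose first that two consecutive gaps, say $x_2-x_1$ and $x_3-x_2$, tend to zero, and let $x$ be the limit point. Choose linear functionals $\alpha,\beta$ with $\alpha g_\infty(x)>0$ and $(\beta g_\infty/\alpha g_\infty)'(x)>0$. Far along the sequence, $\alpha g$ is positive and $\beta g/\alpha g$ is strictly increasing on $[x_1,x_3]$. So the coefficients of any non-trivial linear relation among $g(x_1),g(x_2),g(x_3)$ strictly alternate in sign. For a non-zero $v\perp\phi(x_4)$, the equation $t_v=0$ is such a relation, with coefficients $m_k\langle\phi(x_k),v\rangle$. This is impossible, because $\langle\phi,v\rangle$ changes sign only once on $S\setminus x_4$.

Otherwise atoms collide only in disjoint pairs. The gap from $\phi(x_k)$ to $\phi(x_{k+1})$ is $(1-s)(x_{k+1}-x_k)+s\pi/2$. Its limit is positive for neighbours that do not collide, and at most $\pi/2$ for those that do. For a colliding pair, $m_k\phi(x_k)+m_{k+1}\phi(x_{k+1})$ therefore tends to a positive multiple of a unit vector in the limiting closed arc, unless both masses tend to zero. So the limit of the equation $t=0$ is a relation over the atoms of $\rho_\infty$ of the kind excluded in the proof of Lemma \ref{atoms}.
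\end{proof}

Call a continuous function $\sigma\colon\mathcal X\times B_4\to[0,1]$ a \emph{cut-off} if it is $1$ on $\mathcal B$ and $0$ near $\mathcal X\times B_3$. Cut-offs form a convex set. Give $B_4$ an invariant metric, let $d$ and $d'$ be the distances to $\mathcal X\times B_3$ and to $\mathcal B$, and fix the cut-off $\sigma=\max\{0,(d-d')/(d+d')\}$. It is invariant under $O(P)$ and under the orthogonal group of Hilbert space. So it is defined for knots in any finite-dimensional $Z$, naturally for isometric inclusions.

By Carath\'eodory's theorem on trigonometric moments \cite[Chapter VI]{KS}, the map $\rho\mapsto(\int z^k\,d\rho)_{k=1}^4$ is a homeomorphism from $B_4$ to the boundary of a convex neighbourhood of $0$ in $\Gamma$. The cone on $B_4$ is thus identified equivariantly with the unit ball $D(\Gamma)$.

\begin{defn}
Let $\lambda$ be the uniform measure on $S$. For a knot $g$ define $t_g\colon D(\Gamma)\to Z\otimes P$ by
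\[
t_g(r\cdot\rho)=t\bigl(g,\ r\rho+(1-r)\lambda,\ \phi_{\rho,\,r\sigma(g,\rho)}\bigr),\qquad r\in[0,1],\ \rho\in B_4 .
\]
\end{defn}

The map $t_g$ is jointly continuous in $g$ and $r\cdot\rho$, and the construction is equivariant for $O(P)\times O(Z)$. By Lemma \ref{atoms} and the definition of a cut-off, $t_g$ has no zeros on the boundary sphere. In the interior the measure has full support, so Lemma \ref{pos} applies.

Consider a family of knots over an oriented manifold $X$ of dimension $2\dim Z-8$, such that the zero set of $t$ in $X\times D(\Gamma)$ is compact. Its \emph{degree} is the signed count of the zeros. This is a homotopy invariant, and it does not depend on the cut-off.

\begin{lem}\label{linear}
Suppose $g=(1,h,A)$, where $A$ is the restriction to $S$ of an affine map with linear part $A'$. If $t_g$ has a zero then $A'=0$. If in a family $A'$ is transverse to $0$, then the degree of the family is that of the subfamily $\{A'=0\}$, suitably oriented, with the components $A$ deleted.
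\end{lem}

\begin{proof}
The first component of $t_g$ is $\int\phi\,d\rho$. Up to a multiple of this, the last is $A'\mu$. By Lemma \ref{pos}(2), $\det\mu>0$ near the zero set of the first component. This proves the first claim. For the second, perturb the other components slightly to be transverse to zero on $\{A'=0\}$. At each zero the Jacobian is then block triangular, and the blocks given by $\mu$ preserve orientation.
\end{proof}

Closing up long knots gives a map $\K_{n,1}\to\Emb(S,\R^n)$, so a class in $H_{2n-6}\K_{n,1}$ has a degree.

\begin{prop}\label{trefoil}
For $n\ge4$, some element of $\pi_{2n-6}\K_{n,1}$ has degree $\pm1$.
\end{prop}

\begin{proof}
First take $\dim Z=4$, where the degree is an isotopy invariant of knots in $S^3$. It vanishes on the unknot by Lemma \ref{pos}(1). Now let $Z=\gamma_2\oplus\gamma_3$, and let $g(z)=(z^2,z^3)$ be the trefoil. Then $t_g$ is an $SO(2)$--equivariant map
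\[
S(\gamma_1\oplus\gamma_2\oplus\gamma_3\oplus\gamma_4)\longrightarrow (Z\otimes\gamma)\setminus0=(\gamma_1\oplus\gamma_3\oplus\gamma_2\oplus\gamma_4)\setminus0 .
\]
The degree of such a map is the ratio of the equivariant Euler classes, which is $\pm24/24$.

For general $n$ we use the family from \cite[Section 3]{Bu}. In the three-crossing diagram of a long trefoil, turn two crossings into double points. Closing up gives an immersion $h_0\colon S\to\R^3$ with $h_0(x_1)=h_0(x_3)$ and $h_0(x_2)=h_0(x_4)$, the $x_k$ being in cyclic order. One of its four resolutions is a trefoil and the others are unknots. Let $b_1,b_2$ be bump functions of height $1$ at $x_1,x_2$, and let $e$ be normal to the plane of the diagram. For $(y_i,v_i)\in S^{n-3}\subset\R\oplus\R^{n-3}$ and small $\epsilon$, the formula
\[
\bigl(h_0+\epsilon(y_1b_1+y_2b_2)e,\ \epsilon(b_1v_1+b_2v_2)\bigr)
\]
defines a family of closed-up long knots over $S^{n-3}\times S^{n-3}$.

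The chords $x_1x_3$ and $x_2x_4$ are not parallel. So there are linear functions $\ell_1,\ell_2$ on $P$ with $\ell_i(x_k)-\ell_i(x_{k+2})=\delta_{ik}$ for $k=1,2$. The $b_i$ satisfy the same equations. Hence moving $b_i$ linearly to $\ell_i$ in the second entry is a homotopy through embeddings. Lemma \ref{linear} now shows that the degree is a signed sum of the degrees of the four resolutions, which is $\pm1$. Finally $\K_{n,1}$ is $(2n-7)$--connected \cite{Bu}, so the Hurewicz theorem applies.
\end{proof}

The same ratio of Euler classes gives the $(a,b)$ torus knot the degree $\pm(a^2-1)(b^2-1)/24$, which is its Casson invariant up to sign.

\section{Restricting a knot to round circles}\label{circles}

This section constructs $\nu$. For the induction in the next section it is constructed on a family of spaces which records both graphing and scanning.

\begin{defn}
For $0\le b\le a\le j$, let $\K(b,a)$ be the space of smooth maps $f\colon\R^j\to\R^n$ which satisfy the support and box conditions for $\K_{n,j}$, preserve the coordinates $x_1,\dots,x_b$, and restrict to an embedding on each slice where $x_{a+1},\dots,x_j$ are constant.
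\end{defn}

Thus $\K(0,j)=\K_{n,j}$, and $\K(a,a)$ is convex. If $\ell=a-b\geq1$, then treating the other $j-\ell$ coordinates as loop parameters gives
\[
\K(b,a)\simeq\Omega^{j-\ell}\K_{n-b,\ell}.
\]
The inclusion $\K(1,j)\subset\K(0,j)$ is graphing.

Let $W=\R^{j+1}$ have basis $e_0,\dots,e_j$, with unit sphere $S^j$. The map
\[
\chi(x,y,u)=\bigl(\sqrt{1-|x|^2/4}+y/2\bigr)e_0+x/2+u/2
\]
embeds the box in $W\oplus U\cong\R^n$, meeting $S^j$ exactly in the cap $\chi(D^j)$. Define the \emph{closure} $\bar f\colon S^j\to W\oplus U$ to be $\chi f\chi^{-1}$ on the cap and the inclusion elsewhere. For $f\in\K(b,a)$, the closure preserves $x_1,\dots,x_b$ and embeds each slice of $S^j$ on which $x_{a+1},\dots,x_j$ are constant.

A round circle in $S^j$ has the form $c+rS(P)$, where $P\in\Gr(W)$, $c\in P^\perp$, $|c|<1$ and $r=\sqrt{1-|c|^2}$. Put
\[
W_{b,a}=\langle e_0,e_{b+1},\dots,e_a\rangle .
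\]
Let $N_{b,a}$ be the manifold of triples $(P,c,p)$ where $P\subset W_{b,a}$ and $p$ is in the interior of the ball $D(\Gamma)$ associated with $P$. It is an open disc bundle over $\Gr(W_{b,a})$. Write $N_a=N_{0,a}$. For $f\in\K(b,a)$, apply Section \ref{degree} to the knots
\[
z\longmapsto\bigl(1,\bar f(c+rz)\bigr).
\]
This gives a section $t_f$ of the bundle $\zeta=(\R\oplus W\oplus U)\otimes\gamma$ over $N_a$.

\begin{lem}\label{support}
As $f$ varies in a compact subset of $\K(b,a)$, the zeros of $t_f$ stay in a compact subset of $N_{b,a}$.
\end{lem}

\begin{proof}
As $r\to0$ the curve $\bar f(c+rz)$, translated and divided by $r$, becomes uniformly $C^2$--close to a non-degenerate ellipse. By Lemma \ref{pos}(1) small circles contribute no zeros. There are no zeros on the boundary of $D(\Gamma)$ either, which gives compactness. For $i\le b$ the coordinate $x_i\circ\bar f=x_i$ is affine on every circle. By Lemma \ref{linear}, $P\perp e_i$ at any zero.
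\end{proof}

For compact $Y\subset N_a$, consider the spectrum of sections of the fibrewise suspension spectrum of $S^\zeta$. Take the homotopy fibre of restriction from $N_a$ to $N_a\setminus Y$. Let $G(b,a)$ be the colimit of these fibres over compact $Y\subset N_{b,a}$. A section $t$ of $\zeta$ without zeros off $Y$ determines a point of the infinite loop space of the fibre, its Euler class. This point is the zero section together with the homotopy $st$, $0\le s\le\infty$. By Lemma \ref{support} we obtain, on singular complexes, maps
\[
\nu\colon\K(b,a)\to\Omega^\infty G(b,a).
\]
The inclusion $\R^j\subset\R^n$ has no zeros, so it maps to the base-point up to contractible choice. The maps $\nu$ are natural in $U$ and equivariant for rotations of $\langle e_{b+1},\dots,e_a\rangle$. For $\ell\ge2$ they form a map from the first to the second of the squares
\begin{equation}\label{squares}
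\begin{CD}\K(b+1,a)@>>>\K(b,a)\\@VVV@VVV\\\K(b+1,a-1)@>>>\K(b,a-1)\end{CD}
\qquad\quad
\begin{CD}G(b+1,a)@>>>G(b,a)\\@VVV@VVV\\G(b+1,a-1)@>>>G(b,a-1).\end{CD}
\end{equation}
On the left all maps are inclusions. On the right the horizontal maps enlarge supports, and the vertical maps restrict to $N_{a-1}$. Put
\[
m=m(b,a)=2(n-a)-j+\ell-5 .
\]

\begin{prop}\label{thom}
$G(b,a)\simeq\Sigma^{-j-1}\Gr(W_{b,a})^{\xi_{n-a}}$. In particular $G(0,j)\simeq G_{n,j}$. The horizontal maps in \eqref{squares} are induced by inclusions of Grassmannians, and the total fibre of the right-hand square is the sphere spectrum $S^m$.
\end{prop}

\begin{proof}
By Atiyah duality, $G(b,a)$ is the Thom spectrum of $\zeta-TN_a$ over $N_{b,a}$. The ball, the centre and the plane contribute
\[
TN_a=\Gamma+\bigl((j+1)-\gamma\bigr)+\bigl((a+1)\gamma-\gamma\otimes\gamma\bigr).
\]
Since $\zeta=(n+1)\gamma$ and $\gamma\otimes\gamma=\gamma_2+\gamma_0$, the difference is $\xi_{n-a}-(j+1)$.

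The fibre of restriction to $N_{a-1}$ is the Thom spectrum over the planes not perpendicular to $e_a$. These deformation-retract onto the planes containing $e_a$, which form $\RP^{\ell-1}$ in $W_{b,a}$ and $\RP^{\ell-2}$ in $W_{b+1,a}$. So the total fibre is the desuspension of a single cell of dimension $(\ell-1)+2(n-a)-2-(j+1)=m+1$.
\end{proof}

The Schubert cells of $\Gr(W_{b,a})$ outside $\Gr(W_{b+1,a})$ have dimensions $\ell-1,\dots,2\ell-2$. So the relative group $\pi_{m+1}(G(b,a),G(b+1,a))$ is cyclic. It is generated by the cell of planes $\langle e_0,\omega\rangle$, where $\omega$ ranges over the hemisphere
\[
H=\{\omega\in\langle e_{b+1},\dots,e_a\rangle:\ |\omega|=1,\ \omega_{b+1}\ge0\}.
\]

\begin{prop}\label{bottom}
If $n$ is large compared with $j$, and $\ell\ge1$, then
\[
\nu_*\colon\pi_{m+1}\bigl(\K(b,a),\K(b+1,a)\bigr)\to\pi_{m+1}\bigl(G(b,a),G(b+1,a)\bigr)
\]
is onto.
\end{prop}

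\begin{proof}
Suppose $b=a-1$. Then $G(a,a)\simeq*$, and $G(a-1,a)\simeq S^k$ with $k=2(n-a)-j-3$. For $\theta\colon S^k\to\K(a-1,a)$, the integer $\nu_*\theta$ is the signed count of zeros on $S^k\times N_a$. The restrictions of $x_1,\dots,x_{a-1}$ to $P$ are transverse coordinates along $N_{a-1,a}$. By Lemma \ref{linear} we may restrict to $P=\langle e_0,e_a\rangle$ and delete those components. What remains is a family of circles in $\R^{n'}$, $n'=n-a+1$, parametrised by $S^k$ and the centre $c\in D^{j-1}$. After translating by $-c$ and deforming the radii to $1$, it is the closure of the family of long knots adjoint to $\theta\in\pi_k\Omega^{j-1}\K_{n',1}$. Since $k+j-1=2n'-6$, Proposition \ref{trefoil} provides a $\theta$ with $\nu_*\theta=\pm1$.

Now let $\ell\ge2$. Choose rotations $R_\omega$ of $\langle e_{b+1},\dots,e_a\rangle$, continuous in $\omega\in H$, with $R_\omega e_a=\omega$. Conjugating the same $\theta$ by $R_\omega$ gives maps in $\K(b,a)$. They preserve every linear function of $x_1,\dots,x_a$ that vanishes on $\omega$. For $\omega\in\partial H$ they therefore lie in $\K(b+1,a)$. This defines a map of pairs
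\[
(H_+\wedge S^k,\ \partial H_+\wedge S^k)\to\bigl(\K(b,a),\K(b+1,a)\bigr),
\]
and $k+\ell-1=m+1$. By equivariance, $\nu$ takes $\{\omega\}\times S^k$ with degree $\pm1$ to the fibre sphere over the plane $\langle e_0,\omega\rangle$. So the image class is the characteristic map of the generating cell.
\end{proof}

\section{Scanning and graphing in the metastable range}\label{scan}

This section shows that the source of $\nu$ is built in the same way as its target. Three bodies of published work are used.

\smallskip\noindent
\textbf{(A) Embedding calculus} \cite{WeE,GW,GK}. Let $Y$ be a connected $n$--manifold with non-empty boundary, and let $q\ge3$. The space of embeddings $D^j\to Y$ fixed on the boundary maps to a tower of spaces $E_k$, and the map to $E_k$ is $(k(q-2)+1-j)$--connected. $E_1$ is the space of immersions. For $k\ge2$, the fibre $L_k$ of $E_k\to E_{k-1}$ is the space of compactly supported sections of a fibration over the space of $k$--element subsets of the open disc. The fibre of this fibration is the total fibre of the cube of configuration spaces of subsets of $k$ points in $Y$. Equivalently, it is the total fibre of the cube obtained from $Y\vee\bigvee_{k-1}S^{n-1}$ by collapsing spheres.

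\smallskip\noindent
\textbf{(B) Scanning} \cite{Go}, \cite[Section 2.6]{GKK}. Let $D^p\subset M^d$ be a neat disc, $d-p\ge3$. Restriction to the two halves of $D^p$ and to their intersection defines a scanning map $\CE(D^p,M)\to\Omega\CE(D^{p-1},M)$. It is equivalent to the inclusion $\CE(D_+,X\setminus D_-)\to\CE(D_+,X)$, where $X$ is the complement of a tubular neighbourhood of $D^{p-1}$ and $D_\pm$ are the two halves of $D^p$ in $X$. If $D'$ is a disjoint neat disc of dimension $p'\le d-3$, then the scanning maps for $M\setminus D'$ and $M$ form a $\bigl(2(d-p-2)+(d-p'-2)\bigr)$--cartesian square.

\smallskip\noindent
\textbf{(C) Orthogonal calculus} \cite{WeO}. A pointed continuous functor $X$ of the inner product space $U$ has a quadratic approximation $X\to T_2X$. The operation $T_2$ preserves homotopy fibres. The map $X\to T_2X$ is an equivalence if $X$ is polynomial of degree at most $2$. Examples are $U\mapsto QS^{2U+\mathrm{const}}$, and hence, by induction over cells, $U\mapsto\Omega^\infty G(b,a)$. If $X\to X'$ is $(3\dim U-\beta)$--connected for some constant $\beta$ and all large $U$, then $T_2X\to T_2X'$ is an equivalence for \emph{every} $U$. This follows by iterating Lemma e.3 of the erratum to \cite{WeO}, after increasing $\beta$ so that the hypothesis is empty for small $U$.

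\smallskip
For $j\ge2$ let $\Phi_{n,j}$ be the homotopy fibre of the scanning map $\PE_{n,j}\to\Omega\PE_{n,j-1}$. Put $\Phi_{n,1}=\PE_{n,1}$. These are functors of $U$, on taking $M=D^j\times D(U)$.

\begin{prop}\label{phi}
For $q\ge3$ there is a $(3q-6)$--connected map $\Phi_{n,j}\to QS^{2q-4}$. Up to natural equivalences it is natural in $U$, with $S^{2q-4}=S^{2U-2}$.
\end{prop}

\begin{proof}
For $\K_{n,1}$ the stage $E_2$ is contractible and $E_3\simeq\Omega^3F(n-1,n-1)$; see \cite{BCSS} and the proof of \cite[Proposition 3.9]{Bu}. The map to $E_3$ is $(3q-6)$--connected. By \eqref{bm}, the map $E_3\to QS^{2n-6}$ is $(3q-5)$--connected. This settles $j=1$.

Let $j\ge2$, and apply (B) with $d=n-1$ and $p=j-1$. Here $X\simeq S^q$, while $X'=X\setminus D_-$ is contractible. The space $\Phi_{n,j}$ is the fibre of $\CE(D_+,X')\to\CE(D_+,X)$. Scan $D_+$ repeatedly, down to a point, using the last statement of (B) with $D'=D_-$. The step which starts from a $(p-i)$--disc gives a $(3q-6+2i)$--connected map of fibres, and it is looped $i$ times. We obtain a $(3q-6)$--connected map
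\[
\Phi_{n,j}\to\Omega^{j-1}\Psi,\qquad\Psi=\operatorname{hofib}\bigl(\CE(*,X')\to\CE(*,X)\bigr).
\]

Map $\CE(*,X)$ to the contractible space of based paths in $X$, and take fibres over the free end-point. This identifies $\CE(*,X)$ with the homotopy fibre of $\Emb_\partial(I,Y)\to\Omega Y$, where $Y=X\times I$. The same holds for $Y'=X'\times I$. For both manifolds $E_1$ is the product of the loop space with $\Omega S^{n-1}$. So by (A), $\Psi$ is the limit of a tower whose layers are the fibres of $L_k(Y')\to L_k(Y)$, for $k\ge2$.

Each $L_k$ is the $k$--fold loop space of the total fibre in (A). Collapsing $Y\simeq S^q$ gives a retraction of $L_k(Y)$ onto $L_k(Y')$. Hence the $k$th layer is
\[
\Omega^{k+1}F(q,n-1,\dots,n-1),
\]
with $k-1$ entries equal to $n-1$. Its homotopy starts in dimension $q-2+(k-1)(n-3)$. After looping $j-1$ times, the layers with $k\ge3$ start in dimension at least $3q+j-7\ge3q-5$. The layer with $k=2$ becomes $\Omega^{j+2}F(q,n-1)$. By \eqref{bm} this has a $(3q-5)$--connected map to $\Omega^{j+3}QS^{q+n-1}=QS^{2q-4}$.

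The scanning maps and the tower are natural in $U$. So are the spheres $S^q=S(\R^2\oplus U)$ and $S^{n-1}=S(\R^{j+1}\oplus U)$.
\end{proof}

\begin{lem}\label{tfib}
For $n-a\ge3$, the total fibre of the left-hand square in \eqref{squares} is $\Omega^{j-\ell+1}\Phi_{n-b,\ell}$.
\end{lem}

\begin{proof}
The square is the $(j-\ell)$--fold looping of the corresponding square for $\K_{n-b,\ell}$, so assume $b=0$ and $a=j$. Restrict maps to the half-spaces $\pm x_j\ge0$ and to the hyperplane $x_j=0$. For slicewise embeddings this gives a homotopy cartesian square, in which the half-spaces contribute contractible path spaces. For embeddings the half-spaces again contribute contractible spaces, since they are collars. On the hyperplane the two notions agree. So both vertical maps in the square are scanning maps. The fibre sequence
\[
\Omega\Emb(A,M)\xrightarrow{\gr}\Emb(A\times I,M\times I)\to\CE(A,M)
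\]
is natural for restriction in $A$. The map on horizontal fibres is therefore the looping of $\PE_{n,j}\to\Omega\PE_{n,j-1}$.
\end{proof}

Fix $j$. Call a map \emph{highly connected} if it is $(3n-\beta)$--connected for some constant $\beta$ and all large $n$.

\begin{prop}\label{large}
Every $\nu\colon\K(b,a)\to\Omega^\infty G(b,a)$ is highly connected.
\end{prop}

\begin{proof}
Let $\mathcal F(b,a)$ be the fibre of $\K(b+1,a)\to\K(b,a)$, and let $\mathcal F'(b,a)$ be the corresponding fibre for $\Omega^\infty G$. We show by induction on $\ell$ that $\nu\colon\mathcal F(b,a)\to\mathcal F'(b,a)$ is highly connected.

The following observation is used. Suppose $X$ has some highly connected map to $QS^m$, and $\nu\colon X\to QS^m$ is onto on $\pi_m$. Then $\nu$ is highly connected. Indeed $m$ is $2n$ minus a constant, so by Freudenthal's theorem a generator $S^m\to X$ and its composite with $\nu$ are both highly connected.

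For $\ell=1$ we have $\mathcal F(b,a)\simeq\Omega^j\Phi_{n-b,1}$ and $\mathcal F'(b,a)\simeq QS^m$. Propositions \ref{phi} and \ref{bottom} allow us to apply the observation.

For $\ell\ge2$ let $\mathcal T$ and $\mathcal T'\simeq QS^m$ be the total fibres of the squares \eqref{squares}. By Lemma \ref{tfib} and Proposition \ref{phi}, $\mathcal T$ has a highly connected map to $QS^m$. Consider the exact sequence
\[
\pi_{m+1}\mathcal F(b,a-1)\to\pi_m\mathcal T\to\pi_m\mathcal F(b,a)\to\pi_m\mathcal F(b,a-1)
\]
and its primed analogue. By induction $\nu$ is bijective on the outer terms. By Proposition \ref{bottom} it is onto on the third. So it is onto on $\pi_m\mathcal T$, and $\mathcal T\to\mathcal T'$ is highly connected. The five lemma completes the induction.

Since $\K(a,a)$ and $G(a,a)$ are contractible, the proposition follows by descending induction on $b$. All the spaces involved are simply connected for large $n$.
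\end{proof}

\begin{thm}\label{main}
Let $j\ge1$ and $q=n-j\ge3$.
\begin{enumerate}
\item The map $\nu\colon\K_{n,j}\to\Omega^\infty G_{n,j}$ is $(3n-4j-5)$--connected. It is the quadratic approximation of $\K_{n,j}$ as a functor of $U$.
\item For $j\ge2$, graphing and the inclusion $\Gr(\R^j)\subset\Gr(\R^{j+1})$ form a $(3q-7)$--cartesian square
\[
\begin{CD}\Omega\K_{n-1,j-1}@>\gr>>\K_{n,j}\\@VVV@VV\nu V\\\Omega^{\infty+1}G_{n-1,j-1}@>>>\Omega^\infty G_{n,j}\end{CD}
\]
whose vertical maps are $(3n-4j-5)$--connected.
\item $\pi_i\PE_{n,j}\cong\pi_i^s\bigl(\Sigma^{q-2}\RP^{n-3}_{q-2}\bigr)$ for $i\le3q-7$.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{large} and (C), $\nu$ identifies $\Omega^\infty G(b,a)$ with $T_2\K(b,a)$ for every $U$. It remains to estimate the connectivity of the maps to $T_2$.

By Proposition \ref{phi} and (C), $T_2\Phi_{n,j}\simeq QS^{2q-4}$, and $\Phi_{n,j}\to T_2\Phi_{n,j}$ is $(3q-6)$--connected. Now induct on $j$ in the fibre sequence
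\[
\Phi_{n,j}\to\PE_{n,j}\to\Omega\PE_{n,j-1},
\]
whose base has co-dimension $q+1$. We find that $\PE_{n,j}$ and $T_2\PE_{n,j}$ are simply connected, and that
\begin{equation}\label{pq}
\PE_{n,j}\to T_2\PE_{n,j}\quad\text{is $(3q-6)$--connected.}
\end{equation}
For $j=1$ this is (1). For $j\ge2$ use \eqref{pe}. The map on total spaces is $(3q-6)$--connected, and by induction the map on base spaces is $(3q-j-4)$--connected. So the map on fibres is $(3q-j-5)$--connected, and $3q-j-5=3n-4j-5$. This proves (1).

The square in (2) is $\nu$ applied to $\K(1,j)\subset\K(0,j)$. Its rows are pulled back from the path fibrations of $\PE_{n,j}$ and $T_2\PE_{n,j}$. So (2) follows from \eqref{pq} and (1).

For (3), the same square shows that $T_2\PE_{n,j}$ has the homotopy groups of $G(0,j)/G(1,j)$ in positive dimensions. The complement of $\Gr(\R^j)$ in $\Gr(\R^{j+1})$ is the total space of $L^\perp$, where $L$ is the tautological line bundle over $\RP^{j-1}$. There every $\gamma_k$ restricts to $1+L$. So the quotient is the Thom spectrum of
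\[
(q-1)(1+L)+(j-L)-(j+1)=(q-2)(1+L)
\]
over $\RP^{j-1}$, which is the stated space.
\end{proof}

By (2), $\nu$ is also a homomorphism on $\pi_0$, because $\gr$ induces a surjective homomorphism $\pi_1\K_{n-1,j-1}\to\pi_0\K_{n,j}$ \cite{Bu}.

\section{The end of the metastable range}\label{end}

This section shows where $\nu$ stops being an equivalence. Let $\mathcal R_{n,j}$ be its homotopy fibre over the base-point, and put $d=3n-4j-5$.

\begin{thm}\label{sharp}
Let $q\ge3$.
\begin{enumerate}
\item If $j\ge2$ and $d\ge0$, then $\pi_d\mathcal R_{n,j}$ is $\Z_3$ for $q$ odd and $0$ for $q$ even.
\item The map $\nu$ is $\kappa$--connected, where $\kappa=d+1$ if $j\geq2$ and $q$ is even, and $\kappa=d$ otherwise. If $\kappa\ge0$, it is not $(\kappa+1)$--connected.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{pe} and \eqref{pq}, the connecting map
\begin{equation}\label{rr}
\pi_{i+1}\mathcal R_{n-1,j-1}\to\pi_i\mathcal R_{n,j}
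\end{equation}
is bijective for $0\le i\le3q-8$ and onto for $i=3q-7$. This will reduce the calculation to $j=2$ and $j=3$.

For a functor $X$ of $U$, let $RX$ be the fibre of $X\to T_2X$. The operation $R$ preserves fibre sequences. Goodwillie's quadratic approximation to a sphere $S^a=S^{U+\mathrm{const}}$ is polynomial of degree $2$ in $U$, and the map to it is $(3a-2)$--connected \cite{Go3}. So the homotopy of $RS^a$ starts in dimension at least $3a-2$.

Apply this to the tower (A) for $\K_{n,j}$. The stage $E_1$ is the $j$--fold loop space of the Stiefel manifold $V_{n,j}$, an iterated bundle of spheres $S^q,\dots,S^{n-1}$. The layer $L_k$ is built by finitely many fibre sequences from at most $jk$--fold loop spaces of $F(n-1,\dots,n-1)$. Using \eqref{bm} for $L_3$, the homotopy of $RE_1$, $RL_2$ and $RL_3$ starts in dimensions at least
\[
3q-j-2,\qquad 3q+j-5,\qquad 3q-5
\]
respectively. So $RE_3$ starts in dimension at least $d+2$ if $j=2$, and at least $d+3$ if $j=3$.

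The fibre of $\K_{n,j}\to E_3$ has trivial quadratic approximation, by (A) and (C). Its map to $L_4$ is $(d+q-2)$--connected. Therefore
\[
\pi_d\mathcal R_{n,2}\cong\pi_dL_4\quad(j=2),\qquad
\pi_{d+1}\mathcal R_{n,3}\cong\pi_{d+1}L_4\quad(j=3,\ q\ge4).
\]

Let $C$ be the space of $4$--element subsets of $\R^j$. It is a connected $4j$--manifold with orientation character $\mathrm{sgn}^j$. The fibre $F(n-1,n-1,n-1)$ has its first homotopy group in dimension $3n-5=d+4j$. This group has rank two and is spanned by triple Whitehead products. The next group is its reduction mod $2$. Let $\Lambda$ be the first group, as a $\Sigma_4$--module, tensored with $\mathrm{sgn}^j$. Obstruction theory and Poincar\'e duality give $\pi_dL_4=H_0(C;\Lambda)$. When this vanishes, they also give $\pi_{d+1}L_4=H_1(C;\Lambda)$.

The subgroup $\Sigma_3$ permutes the three spheres, so as a $\Sigma_3$--module $\Lambda=\mathrm{Lie}(3)\otimes\mathrm{sgn}^{n+j}$. It has generators $u_1,u_2,u_3$, permuted cyclically, with $u_1+u_2+u_3=0$. One transposition sends $u_1$ to $(-1)^{q+1}u_1$. Every two-dimensional rational representation of $\Sigma_4$ is trivial on the Klein four-group $V$. Hence
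\[
H_0(C;\Lambda)=\Lambda_{\Sigma_4}=\Lambda_{\Sigma_3}=\begin{cases}\Z_3&q\text{ odd},\\0&q\text{ even}.\end{cases}
\]
This proves (1) for $j=2$, and \eqref{rr} gives it for all $j\geq2$. For $q$ even it shows that $\nu$ is $(d+1)$--connected when $j=2$. The induction on $j$ in the proof of Theorem \ref{main} extends this to all $j\ge2$.

It remains to prove sharpness. For $q$ odd and $j\ge2$ this is (1). For $q$ odd and $j=1$ it follows from the surjectivity in \eqref{rr}.

Let $q$ be even and $j=3$. Then $\pi_1C=\Sigma_4=V\rtimes\Sigma_3$, so $H_1(C;\Lambda)$ contains $(V\otimes\Lambda)_{\Sigma_3}$ as a summand. Both $V$ and $\Lambda/2$ are the irreducible two-dimensional $\mathbb F_2\Sigma_3$--module, which is self-dual. So the summand is non-zero, and $\pi_{d+1}\mathcal R_{n,3}\ne0$. By \eqref{rr} the same follows for $j=2$ and for $j>3$.

Finally let $q$ be even and $j=1$. The classical weight system of order three gives a non-zero class in $H^{3n-9}(\K_{n,1};\mathbb Q)$, since Vassiliev's spectral sequence collapses rationally \cite{LTV}. But $H^{3n-9}(QS^{2n-6};\mathbb Q)=0$, so $\nu$ is not $(3n-8)$--connected.
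\end{proof}

\section{Computations and questions}\label{comp}

Write $w_i=w_i(\gamma)$. The twisted Euler class of $\gamma_k$ is $k$ times that of $\gamma$, so $w(\gamma_k)=1+w_1+kw_2$ and
\[
w(\xi_q)=(1+w_1+w_2)^{q-1}.
\]
For $j>1$ the bundle $\xi_q$ is orientable exactly when $q$ is odd. This accounts for the alternation of $\Z$ and $\Z_2$ in the first homotopy group of $\K_{n,j}$. The second group is as follows.

\begin{cor}\label{second}
Let $q\ge3$, $2n-3j-2\ge0$ and $(n,j)\ne(4,1)$. Then
\[
\pi_{2n-3j-2}\K_{n,j}\cong\begin{cases}
\Z_2& j=1,\\
\Z_{12}& j\ge2,\ q=3,\\
\Z_4& j\ge2,\ q\equiv3\pmod4,\ q>3,\\
\Z_2\oplus\Z_2& j\ge2,\ q\equiv1\pmod4,\\
\Z_2& j=2,\ q\equiv0\pmod 4,\\
0&\text{otherwise.}
\end{cases}
\]
\end{cor}

\begin{proof}
Let $B=\Gr(\R^{j+1})$. For $q>3$ the group is $\Omega_1(B;\xi_q)$, which is $\Z_2$ if $j=1$. For $j\ge2$ the Atiyah--Hirzebruch spectral sequence gives an exact sequence
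\[
H_2(B;\widetilde\Z)\xrightarrow{\,w_2(\xi_q)\,}\Z_2\to\Omega_1(B;\xi_q)\to H_1(B;\widetilde\Z)\to0 .
\]
Here the coefficients are twisted by $(q-1)w_1$, and $w_2(\xi_q)=(q-1)w_2+\binom{q-1}2w_1^2$.

For $q$ odd, $H_1=\Z_2$, and $w_1^2=\mathrm{Sq}^1w_1$ vanishes on integral classes. So the group has order four. It is cyclic exactly when $w_2(\xi_q)$ is non-zero on $\Gr(\R^3)=\RP^2$, that is, when $q\equiv3\pmod4$.

For $q$ even, $H_1=0$. If $j\ge3$ then $w_2(\xi_q)$ is non-zero on $\mathbb C\mathrm P^1\subset B$. If $j=2$ then $w_2=w_1^2$ is non-zero on the twisted fundamental class of $\RP^2$, so $w_2(\xi_q)\ne0$ exactly when $q\equiv2\pmod4$.

For $q=3$ and $j\in\{2,3\}$, Theorem \ref{sharp} gives an exact sequence
\[
\Omega_2(B;\xi_3)\to\Z_3\to\pi_{4-j}\K_{n,j}\to\Z_4\to0 .
\]
The first group is $2$--primary because $H_2(B;\Z[\frac12])=0$, and the third is abelian. So the third is $\Z_{12}$. The remaining case $(n,j)=(7,4)$ is Haefliger's \cite{Ha}.
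\end{proof}

For $j\ge4$ these values agree, through graphing, with the groups of Haefliger and Milgram listed in \cite[Section 5]{Bu}. For $j=2$ they give $\pi_2\K_{5,2}\cong\Z_{12}$ and $\pi_6\K_{7,2}\cong\Z_2\oplus\Z_2$, whose structure was asked for there. That section also observes that $\K_{n,j}\to\K_{n+j,j}$ is null-homotopic, and asks how many extra dimensions are really needed.

\begin{cor}
Let $q\ge3$ and $n\ge3j$. The inclusion $\K_{n,j}\to\K_{n+i,j}$ is null-homotopic if and only if $i\ge j$.
\end{cor}

\begin{proof}
It suffices to show that the inclusion is essential for $i=j-1$. By naturality in $U$, it covers the map $G_{n,j}\to G_{n+j-1,j}$ induced by $\xi_q\subset\xi_q+(j-1)\gamma$. This pulls the mod $2$ Thom class back to $w_2^{j-1}$ times the Thom class. That is the non-zero top class of $G_{n,j}$, in dimension $2n-j-5$.

The counit $\Sigma^\infty\Omega^\infty G_{n,j}\to G_{n,j}$ is $2(2n-3j-3)$--connected, and $\nu$ is $(3n-4j-5)$--connected. When $n\ge3j$ both numbers are at least $2n-j-5$. So the class remains non-zero in $H^*(\K_{n,j};\Z_2)$, and it is pulled back from $\K_{n+j-1,j}$.
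\end{proof}

The methods above leave the following open.

\begin{question}\quad
\begin{itemize}
\item For $q\ge3$ and $n<3j$, is $\K_{n,j}\to\K_{n+j-1,j}$ still essential?
\item Theorem \ref{sharp} finds only where the homotopy of $\mathcal R_{n,j}$ begins. Does the cubic approximation of $\K_{n,j}$ have a similar description, using round circles and round $2$--spheres in $S^j$?
\end{itemize}
\end{question}

\end{document}
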